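# Washington's conjecture on class numbers in $\mathbb Z_\ell$-extensions: the anticyclotomic case and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p\ne\ell$ be primes. Washington conjectured in 1975 that in a $\mathbb Z_\ell$-extension of a number field, the exponent of $p$ in the class number of the $n$-th layer is $\mu\ell^n+\nu$ for large $n$. We prove this, with $\mu=0$, for the anticyclotomic $\mathbb Z_\ell$-extension of every imaginary quadratic field and all $p\neq\ell$. We then show that the conjecture is false in general. In an explicit $\mathbb Z_5$-extension of $\mathbb Q(\mu_9)$, the $3$-part of the class number eventually grows at every second step only.

## 1. Introduction

Let $h_n$ be the class number of the $n$-th layer of a $\mathbb Z_\ell$-extension, and let $p\neq\ell$. Washington [W1, p. 192] (see also [LV]) conjectured that
$$\operatorname{ord}_p h_n=\mu\ell^n+\nu\qquad(n\gg0).$$

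The main previous results are the following.

* Washington [W2] proved that $\operatorname{ord}_p h_n$ is bounded for the cyclotomic $\mathbb Z_\ell$-extension of an abelian field.
* Let $K$ be imaginary quadratic of class number one, with $p,\ell\ge5$ both split. Lamplugh [L] proved boundedness for the $\mathbb Z_\ell$-extension ramified at one prime above $\ell$, over suitable abelian extensions of $K$.
* Under the same hypotheses on $K,p,\ell$, Kundu and Lei [KuL] treated the anticyclotomic extension over certain ray class fields of degree prime to $p$. They use Hida's theorem that Hecke $L$-values are nonzero mod $p$ for all but finitely many twists. A gap in the proof of that theorem is discussed in [BHTY], which proves such non-vanishing for self-dual characters.

Let $K$ be any imaginary quadratic field, and let $K_\infty=\bigcup K_n$ be its anticyclotomic $\mathbb Z_\ell$-extension.

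**Theorem A.** *Let $p\ne\ell$ be any primes and $F/K$ a finite abelian extension. Suppose that each prime of $K$ whose ramification index in $F$ is divisible by $p$ either divides $\ell$ or is split over $\mathbb Q$. Then $\operatorname{ord}_p h(FK_n)$ is constant for large $n$.*

This covers $F=K$ and the ring class fields of conductor $\ell^n$, with no condition on $K$, $\ell$ or $p\ne\ell$. A single prime violating the hypothesis can destroy the conjectured formula.

**Theorem B.** *Let $K=\mathbb Q(\sqrt{-3})$, $F=\mathbb Q(\mu_9)$ and $\ell\equiv5\pmod 6$. Put $e_n=\operatorname{ord}_3h(FK_n)$. For all large $n$,*
$$e_n-e_{n-1}=\begin{cases}\ell^n-\ell^{n-1}& n\text{ even},\\ 0& n\text{ odd}.\end{cases}$$
*Thus $e_n/\ell^n$ has the two limit points $\ell/(\ell+1)$ and $1/(\ell+1)$, and Washington's conjecture fails for $FK_\infty/F$.*

I know of no earlier counterexample.

**Method.** Karighattam [K] identifies the Kummer class of a Heegner point with the value of a modular unit. By the limit formula and the class number formula, indivisibility of a class number then makes this class nontrivial. We run that implication backwards: we prove geometrically that such Kummer classes are nontrivial, and deduce indivisibility of class numbers.

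The geometric step adapts the work of Vatsal [V] and Cornut [C] on Mazur's conjecture. The trace argument, the separation of the genus subgroup and the use of Ihara's theorem come from there. Theorem B was suggested by Greenberg's observation that anticyclotomic root numbers alternate when $\ell$ is inert, although root numbers do not appear in the proof.

**Notation.** Fix $K\subset\mathbb C$, of discriminant $D$. Write $\mathcal O_K=\mathbb Z\tau_0+\mathbb Z$ with $\operatorname{Im}\tau_0>0$, and put $\tau_m=\ell^m\tau_0$. For a rational prime $v$, put $\mathcal O_v=\mathcal O_K\otimes\mathbb Z_v$. Let $\widehat K$ be the finite adeles, $G=\operatorname{Gal}(K^{ab}/K)$, and $t\mapsto[t]$ the Artin map. We also view characters of $G$ as idele characters.

Let $R\subset\mathbb C$ be the localisation, at a prime above $p$, of the ring generated by $\mu_p$ and all roots of unity of order prime to $p$. It is a discrete valuation ring with residue field $k=\overline{\mathbb F}_p$. We normalise $\operatorname{ord}p=1$.

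Let $\mathcal U$ be $(K^{ab})^\times$ modulo roots of unity, written additively. It is torsion-free, and $\mathcal U/p$ is $(K^{ab})^\times$ modulo $p$-th powers.

**Lemma 1.** *Let $K(\mu_p)\subset L\subset K^{ab}$, and let $y\in L^\times$ be a $p$-th power in $K^{ab}$. If $\sigma\in G$ fixes $\mu_p$, then $\sigma y/y\in L^{\times p}$.*

*Proof.* Write $y=z^p$. For $\rho\in\operatorname{Gal}(K^{ab}/L)$, the element $\rho z/z\in\mu_p$ is fixed by $\sigma$. As $G$ is abelian, $\rho$ fixes $\sigma z/z$. ∎

## 2. Siegel functions

We use the following classical facts ([KL, Chs. 2 and 11], [dS, Ch. II]). The identities in (S1)–(S3) hold up to roots of unity. Put $e(z)=e^{2\pi iz}$.

**(S1)** For $a\in\mathbb Q^2\setminus\mathbb Z^2$, the Siegel function $g_a$ is a modular unit with cyclotomic Fourier coefficients. It depends only on $\pm a$ mod $\mathbb Z^2$, and $g_a\circ\gamma=g_{a\gamma}$ for $\gamma\in SL_2(\mathbb Z)$. For $0\le a_1<1$,
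$$g_a(\tau)=e\big(\tfrac12B_2(a_1)\tau\big)\prod_{j\ge0}\big(1-e((j+a_1)\tau+a_2)\big)\prod_{j\ge1}\big(1-e((j-a_1)\tau-a_2)\big).$$

**(S2)** For $\Lambda=\mathbb Z\omega_1+\mathbb Z\omega_2$ and $z=a_1\omega_1+a_2\omega_2$, put $g(z,\Lambda)=g_a(\omega_1/\omega_2)$. This equals $\mathfrak k(z,\Lambda)\Delta(\Lambda)^{1/12}$, where $\mathfrak k$ is the Klein form. For lattices $\Lambda'\subset\Lambda$,
$$g(z,\Lambda)=\prod_{z'\in(z+\Lambda)/\Lambda'}g(z',\Lambda'),\qquad \prod_{0\ne z\in\Lambda/\Lambda'}g(z,\Lambda')^{12}=\frac{\Delta(\Lambda)}{\Delta(\Lambda')}.$$

**(S3)** If $z\in K$ and $\Lambda\subset K$, then $g(z,\Lambda)\in K^{ab}$ and $[t]g(z,\Lambda)=g(t^{-1}z,t^{-1}\Lambda)$. For an ideal $\mathfrak f\neq\mathcal O_K$, quotients of conjugates of $g(1,\mathfrak f)$ over $K$ are units.

**(S4)** Let $\theta$ be a character of $G$ with values in $R$ and conductor $\mathfrak f$. Assume that no root of unity $\ne1$ in $K$ is $\equiv1$ mod $\mathfrak f$. With $K(\mathfrak f)$ the ray class field, put
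$$\varepsilon_\theta=\sum_{\sigma\in\operatorname{Gal}(K(\mathfrak f)/K)}\theta(\sigma)\,\sigma g(1,\mathfrak f)\in\mathcal U\otimes R.$$
Kronecker's limit formula says $L'(0,\theta)=-\operatorname{Log}\varepsilon_\theta$, where $\operatorname{Log}$ is the $R$-linear extension of $y\mapsto\log|y|^2$.

Call $\Phi_v:\mathbb Z_v^2\to R$ **sharp of level $v^j$** ($j\geq1$) if it is periodic mod $v^j$ and there are primitive vectors $x\equiv x'\pmod{v^{j-1}}$ with $\Phi_v(x)\ne\Phi_v(x')$ in $k$. Taking $j$ minimal gives the following criterion.

> $(*)$ A locally constant function is sharp if it is supported on the primitive vectors, is nonconstant on them, and its distinct values remain distinct in $k$.

Let $\mathcal F$ be the field of modular functions over $\mathbb C$ of all congruence levels. The next lemma uses the leading-coefficient method of [KL, Ch. 4].

**Lemma 2.** *Let $N=\prod v^{j_v}\ge3$ and $\Phi=\prod_{v\mid N}\Phi_v$, with $\Phi_v$ sharp of level $v^{j_v}$. Suppose that $\Phi$, as a function on $(\mathbb Z/N)^2$, is even and vanishes on the $2$-torsion. Then*
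$$G_\Phi=\sum_{a\in(\mathbb Z/N)^2/\pm1}g_{a/N}\otimes\Phi(a)$$
*is nonzero in $\mathcal F^\times\otimes k$.*

*Proof.* Suppose it is zero. Take any $\mathbb F_p$-linear map $\lambda:k\to\mathbb F_p$. Lift $\lambda\circ\Phi$ to an even integer-valued function $\Psi$ vanishing on the $2$-torsion. Then $\prod g_{a/N}^{\Psi(a)}$ is a $p$-th power in $\mathcal F$. Put $t=e(\tau/N)$ and $\zeta=e(1/N)$. By (S1), this product is a monomial times
$$1-\Big(\sum_{b\bmod N}\Psi(1,b)\zeta^b\Big)t+\cdots\in\mathbb Z[\zeta][[t]].$$
The $p$-th root of this series with constant term $1$ has coefficients in $\mathbb Q(\zeta)$. It comes from a congruence modular function holomorphic on the upper half-plane, so its denominators are bounded [S, Thm. 3.52]. By Gauss's lemma it is integral. Hence $\sum_b\Psi(1,b)\zeta^b\in p\mathbb Z[\zeta]$.

Let $b_v\in\mathbb Z/N$ have $v$-component $v^{j_v-1}$ and all other components $0$. In $\mathbb Z[T]/(T^N-1)$, the element $\prod_v(1-T^{-b_v})$ vanishes at every imprimitive $N$-th root of unity. It therefore annihilates the $N$-th cyclotomic polynomial, and its product with $\sum_b\Psi(1,b)T^b$ is divisible by $p$. Taking the constant coefficient and varying $\lambda$ gives
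$$\prod_v\big(\Phi_v(1,0)-\Phi_v(1,v^{j_v-1})\big)=0\quad\text{in }k.$$

The same argument applies to $G_\Phi\circ\gamma$ for all $\gamma\in SL_2(\mathbb Z)$. The components of $\gamma$ mod $N$ can be chosen independently. So for some $v$, with $j=j_v$,
$$\Phi_v(x)=\Phi_v(x+v^{j-1}y)\text{ in }k\qquad\text{whenever }\det(x,y)=1.$$
Modulo $v^j$, these moves connect any two primitive vectors that are congruent mod $v^{j-1}$. For $j\ge2$, this holds because the allowed $y$ generate $\mathbb F_v^2$. For $j=1$, the equivalence relation they generate is $SL_2(\mathbb F_v)$-invariant, and the class of $(1,0)$ is stable under both elementary matrices. This contradicts sharpness. ∎

## 3. Kummer classes of CM points

Call $\sigma\in G$ **$\ell$-rational** if $\sigma=[t]$ with $t_\ell\in K^\times\mathbb Q_\ell^\times$. For $N\ge3$, let $Y(N)/\mathbb Q$ classify elliptic curves with a basis of the $N$-torsion. Its CM points by $K$ form the set $K^\times\backslash GL_2(\mathbb A_f)/U(N)$. An **$\ell$-isogeny class** is the image there of a $GL_2(\mathbb Q_\ell)$-orbit. We quote two theorems.

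**Cornut–Vatsal** [CV, Cor. 2.10 and §3]. *Let $q\nmid N\ell$ be inert in $K$, and let $\operatorname{red}$ be reduction at a fixed place above $q$. Let $\sigma_1,\dots,\sigma_r\in G$ be pairwise distinct modulo $\ell$-rational elements. For all but finitely many $x$ in a given $\ell$-isogeny class,*
$$\{(\operatorname{red}\sigma\sigma_ix)_i:\sigma\in\operatorname{Gal}(K^{ab}/K(\mu_N))\}$$
*is the set of all tuples $(s_i)$ with $s_i$ supersingular and on the same geometric component as $\operatorname{red}\sigma_ix$.*

**Ihara** [I]. *Let $q\equiv-1\pmod N$ be prime, and let $X$ be the compactification of a component of $Y(N)_{\mathbb F_{q^2}}$. Its supersingular points are $\mathbb F_{q^2}$-rational. There is no connected étale cover of $X$ of degree $>1$ in which they all split completely.*

**Proposition 3.** *Let $\sigma_1=1,\sigma_2,\dots,\sigma_r\in G$ be pairwise distinct modulo $\ell$-rational elements. Let $f_1,\dots,f_r$ be products of Siegel functions, with $f_1\notin\mathcal F^{\times p}$. For all large $m$, the number*
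$$y_m=\prod_i\sigma_i\big(f_i(\tau_m)\big)$$
*is not a $p$-th power in $K^{ab}$.*

*Proof.* Choose $N\geq 3$ such that all $f_i$ are units on the $\mathbb Q$-scheme $Y(N)$. Replace $N$ by $pN$. Then $p$ divides the order of $f_1$ at every cusp.

Choose a large prime $q\equiv-1\pmod{ND}$ and a place above it. The prime $q$ is inert in $K$. As $q$ is large, the $f_i$ reduce to units with the same orders at the cusps, and the cover $z^p=f_1$ remains geometrically irreducible.

Let $x_m\in Y(N)$ be the point given by $\tau_m$. It is represented by $\operatorname{diag}(\ell^{-m},1)\in GL_2(\mathbb A_f)$, whose prime-to-$\ell$ part lies in a compact group. So the $x_m$ lie in finitely many $\ell$-isogeny classes. They are distinct, since their conductors differ.

The field $L=K(x_m)$ is abelian over $K$ and contains $\mu_N$. The prime $q$ splits completely in $L/K$. Indeed, $\mathcal O_q^\times$ fixes $x_m$, and the idele $-q\in K_q^\times$ is congruent mod $K^\times$ to a scalar in $U(N)$.

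Suppose that $m$ is large and $y_m$ is a $p$-th power in $K^{ab}$. By Lemma 1, the class of
$$\sigma y_m=\prod_if_i(\sigma\sigma_ix_m)$$
in $\mathbb F_{q^2}^\times/\mathbb F_{q^2}^{\times p}$ is independent of $\sigma\in\operatorname{Gal}(K^{ab}/K(\mu_N))$. By Cornut–Vatsal, we can fix the reductions for $i\ge2$ and let the first run through all supersingular points of its component $X$. So $f_1$ has a constant class $c$ on those points.

Since $\mu_p\subset\mathbb F_{q^2}$, these points all split completely in the connected étale cover $z^p=f_1/c$ of $X$. This contradicts Ihara's theorem. ∎

## 4. Indivisibility of elliptic units

**Theorem 4.** *Let $\psi$ be a character of $G$ of finite order prime to $p$. For all but finitely many finite-order characters $\chi$ of $\operatorname{Gal}(K_\infty/K)$, the element $\varepsilon_{\psi\chi}$ is nonzero in $\mathcal U\otimes k$.*

*Proof.* **Step 1: Galois groups.** Put
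$$W_m=(\mathbb Z_\ell+\ell^m\mathcal O_\ell)^\times\times\prod_{v\ne\ell}\mathcal O_v^\times,\qquad W_\infty=\bigcap_m W_m .$$
For $m\ge2$ we have $W_m\cap K^\times=\{\pm1\}$, $W_m/W_\infty\cong\mathbb Z_\ell$ and $[W_m:W_{m+1}]=\ell$.

Let $H=\operatorname{Gal}(K^{ab}/K_\infty)$. Then $H/[W_\infty]$ is the finite torsion subgroup of $G/[W_\infty]$, so $H\cap[W_m]=[W_\infty]$. There is an integer $s$ such that $W_{n+s}$ maps onto $\operatorname{Gal}(K_\infty/K_n)$ for all large $n$.

Let $H_0$ be the group of $\ell$-rational elements of $H$. For $v\mid D$ with $v\ne\ell$, let $\pi_v$ be a uniformiser of $\mathcal O_v$. We claim that the $[\pi_v]$ form an $\mathbb F_2$-basis of $H_0/[W_\infty]$.

They lie in $H_0$ because $\pi_v^2\in\mathbb Q^\times W_\infty$. Next, if an idele $t$ has $t_\ell=1$ and lies in $\alpha W_\infty$ with $\alpha\in K^\times$, then $\alpha\in K\cap\mathbb Z_\ell^\times\subset\mathbb Q$. This gives independence. Finally, modulo $[W_\infty]$, any element of $H_0$ is $[t]$ with $t_\ell=1$. The same observation, applied to a power of $t$, shows that the ideal of $t$ is fixed by complex conjugation. It is therefore a rational ideal times a product of ramified primes. This proves the claim.

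Fix representatives $\sigma_1=1,\dots,\sigma_r$ of $H/H_0$. Put $H_m=H_0[W_m]$ for $m\geq2$. The $\sigma_i$ also represent $H[W_m]/H_m$.

Fix a finite field $k_0\subset k$ containing the values of $\psi$ and $\mu_\ell$ (or $\mu_4$ if $\ell=2$). Let $\ell^c\geq 3$ be the number of $\ell$-power roots of unity in $k_0$. Let $\chi$ have order $\ell^n$ with $n$ large, and put $\theta=\psi\chi$ and $m=n-c+s$. Then $\chi(W_m)=\mu_{\ell^c}$.

The conductor of $\chi$ is stable under conjugation, and $\chi$ is nontrivial on $1+\ell^m\mathcal O_\ell$. So $\ell^m$ divides that conductor. As $n$ is large, it also divides the conductor $\mathfrak f$ of $\theta$.

**Step 2: summing over $H_m$.** Let $\phi:\widehat K\to R$ be even, locally constant and compactly supported, with $\phi(0)=0$. Define
$$u(\phi)=\sum_{z\in(K/\Lambda)/\pm1}g(z,\Lambda)\otimes\phi(z)\in\mathcal U\otimes R,$$
where $\Lambda$ is so small that $\phi$ is $\Lambda$-periodic and vanishes on $\frac12\Lambda$. By (S2), $2u(\phi)$ is independent of $\Lambda$, and hence so is $u(\phi)$. By (S3), $[t]u(\phi)=u(\phi(t\,\cdot))$.

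By (S3), the sum of $\theta(\sigma)\sigma g(1,\mathfrak f)$ over the image of $W_m$ in $\operatorname{Gal}(K(\mathfrak f)/K)$ is $u(\phi^\circ)$. Here $\phi^\circ$ is the product of these local functions:

* at $\ell$, the function $\theta^{-1}$ on $(\mathbb Z_\ell+\ell^m\mathcal O_\ell)^\times$, extended by zero;
* at a prime $\mathfrak q\nmid\ell$ of $K$ where $\psi$ ramifies, $\psi^{-1}\mathbf 1_{\mathcal O_{\mathfrak q}^\times}$;
* at every other $\mathfrak q\nmid\ell$, $\mathbf 1_{\mathcal O_{\mathfrak q}}$.

By Step 1, the sum over the image of $H_m$ is $u(\phi)$. Here $\phi=\prod\phi_v$ is obtained from $\phi^\circ$ by putting
$$\phi_v=\phi_v^\circ+\psi(\pi_v)^{-1}\phi_v^\circ(\pi_v^{-1}\,\cdot)\qquad(v\mid D,\ v\ne\ell).$$
Therefore
$$\varepsilon_\theta=\sum_{\sigma\in G/H_m}\theta(\sigma)\,\sigma u(\phi),\tag{1}$$
and each term depends only on the coset of $\sigma$. So far we have not used that $\psi$ has order prime to $p$.

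**Step 3: bounded level.** The function $\phi$ is supported on $\widehat{\mathbb Z}\tau_m+\widehat{\mathbb Z}$. Write $\Phi=\prod\Phi_v$ for $\phi$ in the basis $(\tau_m,1)$.

Each $\Phi_v$ is either identically $1$ or sharp. Indeed, suppose $v\mid D$, $v\ne\ell$ and $\psi$ is unramified at $v$. Then $\Phi_v$ is periodic mod $v$ and takes the values $1$ and $1+\psi(\pi_v)^{-1}$ on primitive vectors. In all other cases with $\Phi_v\ne1$, criterion $(*)$ applies, since roots of unity of order prime to $p$ remain distinct in $k$.

For $v\ne\ell$, the function $\phi_v$ on $\mathcal O_v$ is independent of $\chi$. Fix $b\ge c$ with $\psi$ trivial on $1+\ell^b\mathcal O_\ell$. As $\chi$ is trivial on $W_{m+c}$, the level of $\Phi_\ell$ divides $\ell^b$. It is at least $\ell^c$, because $\theta(1+\ell^{m+c-1}\tau_0)\neq1$.

Thus $\Phi$ satisfies the hypotheses of Lemma 2 and has $k_0$-valued reduction. It belongs to a finite set independent of $\chi$, and $u(\phi)=G_\Phi(\tau_m)$.

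**Step 4: the trace.** Suppose that (1) vanishes in $\mathcal U\otimes k$. Apply the trace from $k_0(\mu_{\ell^n})$ to $k_0$ to the coefficients. This kills the $\ell^n$-th roots of unity outside $k_0$, and it is multiplication by $\ell^{n-c}\neq0$ on $k_0$. Only the terms with $\sigma\in H[W_m]$ survive, so
$$\sum_{i=1}^r\psi(\sigma_i)\,\sigma_iG_\Phi(\tau_m)=0\quad\text{in }\mathcal U\otimes k_0 .$$

By Lemma 2 there is an $\mathbb F_p$-linear $\lambda:k_0\to\mathbb F_p$ with $(1\otimes\lambda)G_\Phi\ne0$. Let $f_i$ be the product of the $g_{a/N}$ with exponents $\lambda(\psi(\sigma_i)\Phi(a))\in\{0,\dots,p-1\}$. Then $f_1\notin\mathcal F^{\times p}$, but $\prod\sigma_i(f_i(\tau_m))$ is a $p$-th power in $K^{ab}$. Only finitely many tuples $(f_i)$ can occur, so Proposition 3 bounds $m$, and hence $n$. ∎

Theorem B needs one variant.

**Proposition 5.** *In the setting of Theorem B, let $p=3$, $\omega=e(1/3)$, and let $\psi$ be a nontrivial character of $\operatorname{Gal}(F/K)$. For all but finitely many $\chi$, we have $\varepsilon_{\psi\chi}=(1-\omega)\varepsilon'$ with $\varepsilon'\in\mathcal U\otimes R$ nonzero in $\mathcal U\otimes k$.*

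*Proof.* Formula (1) holds with $\phi_3=\psi^{-1}\mathbf 1_\Omega$, where $\Omega=\mathcal O_3\setminus3\mathcal O_3$, and $\phi_v=\mathbf 1_{\mathcal O_v}$ for $v\ne3,\ell$. The function $\phi_\ell$ is $\mathbb Z_\ell^\times$-invariant.

Let $\phi^*$ be $\phi$ with $\phi_3$ replaced by $\mathbf 1_{\mathcal O_3}$. Then $\phi^*-\phi^*(3^{-1}\cdot)$ is $\phi$ with $\phi_3$ replaced by $\mathbf 1_\Omega$. It is killed by $u$, since principal ideles act trivially. Hence $u(\phi)=(1-\omega)u(\phi')$, where $\phi'$ has $3$-component
$$\phi_3'=\frac{\psi^{-1}-1}{1-\omega}\,\mathbf 1_\Omega .$$
Its values $0,-1,-1-\omega$ are distinct in $k$, so it is sharp by $(*)$. Steps 3 and 4 now apply to $\phi'$. ∎

## 5. Proof of Theorem A

Write $A(M)$ for the $p$-part of the class group of $M$. Let $F/K$ be finite abelian and $n$ large. Then $T_n=\operatorname{Gal}(FK_n/FK_{n-1})\cong\operatorname{Gal}(K_n/K_{n-1})$ has order $\ell$.

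Every $\mathbb Z_{(p)}[T_n]$-module splits as $B=B^{T_n}\oplus B^{\rm new}$. We have $A(FK_n)^{T_n}\cong A(FK_{n-1})$, so the change in $\operatorname{ord}_p h$ at step $n$ is $\operatorname{ord}|A(FK_n)^{\rm new}|$.

Put $M=FK_n$, $\Gamma=\operatorname{Gal}(M/K)$ and $U=(\mathcal O_M^\times/\text{torsion})\otimes R$. Call a character $\theta$ of $\Gamma$ *new* if it is nontrivial on $T_n$. By Dirichlet's unit theorem, the $\theta^{-1}$-eigenmodule of $U$ is then free of rank one. Let $y_\theta$ generate it. By (S3), $\varepsilon_\theta=a_\theta y_\theta$ for some $a_\theta\in\operatorname{Frac}R$. Since $\mathcal U\otimes R$ is torsion-free,
$$\varepsilon_\theta=c\,\varepsilon',\ \text{ with }\varepsilon'\in\mathcal U\otimes R\text{ nonzero in }\mathcal U\otimes k\quad\Longrightarrow\quad\operatorname{ord}a_\theta\le\operatorname{ord}c.\tag2$$

**Lemma 6.** *For large $n$, $\ \operatorname{ord}|A(M)^{\rm new}|\le\sum_{\theta\ \rm new}\operatorname{ord}a_\theta$.*

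*Proof.* For an $R$-linear map $f:U^{\rm new}\to\mathbb C$, let $\det f$ be the determinant of
$$y\mapsto\sum_{\sigma\in\Gamma}f(\sigma y)\sigma^{-1}$$
with respect to fixed $R$-bases of $U^{\rm new}$ and $R[\Gamma]^{\rm new}$. This map sends $y_\theta$ to $f(y_\theta)\sum\theta(\sigma)\sigma$. So $\det f=\kappa\prod f(y_\theta)$, with $\kappa$ independent of $f$.

Each $y_\theta$ is nonzero in $U^{\rm new}\otimes_R k$, and $k$ is infinite. So some $R$-valued $f$ makes every $f(y_\theta)$ a unit. Hence $\kappa\in R$.

Up to $R^\times$, $\det\operatorname{Log}$ is the quotient of the regulators of $FK_n$ and $FK_{n-1}$. For large $n$ these fields have the same $p$-power roots of unity. Their class number formulas at $s=0$, together with (S4), give up to $R^\times$
$$|A(M)^{\rm new}|\cdot\kappa\prod_{\theta\text{ new}}\operatorname{Log}y_\theta=\prod_{\theta\text{ new}} L'(0,\theta)=\prod_{\theta\text{ new}} a_\theta\operatorname{Log}y_\theta .$$
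The lemma follows. ∎

If $p\nmid[F:K]$, then Theorem 4, (2) and Lemma 6 show that for large $n$
$$A(FK_n)^{\rm new}=0,\quad\text{and the }\varepsilon_\theta\ (\theta\text{ new})\text{ form an }R\text{-basis of }U^{\rm new}.\tag3$$

Now let $K\subset F'\subset F$ with $[F:F']=p$. Put $M'=F'K_n$ and $J=\operatorname{Gal}(M/M')$. Let $B$ be the Galois group of the maximal abelian $p$-extension of $M'$ that is unramified over $M$. Class field theory gives equivariant exact sequences
$$0\to A(M)_J\to B\to J\to0,\qquad \mathcal O_{M'}^\times/p\to\bigoplus_wJ\to B\to A(M')\to0 .$$
Here $w$ runs over the primes of $M'$ ramified in $M$, and units map to their norm residue symbols. Since $J^{\rm new}=0$, we obtain the exact sequence
$$(\mathcal O_{M'}^\times/p)^{\rm new}\to\Big(\bigoplus_wJ\Big)^{\rm new}\to\big(A(M)^{\rm new}\big)_J\to A(M')^{\rm new}\to0.\tag4$$

Under the hypothesis of Theorem A, each $w$ lies over a prime $\mathfrak q$ of $K$ that divides $\ell$ or is split. Such a prime has open decomposition group in $\operatorname{Gal}(K_\infty/K)$. In the first case it is infinitely ramified. In the second, with $\mathfrak q\nmid\ell$, its Frobenius is $\ell$-rational and is not in $H_0$, by Step 1 of §4.

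So for large $n$ the group $T_n$ fixes every $w$, and the second term of (4) vanishes. By Nakayama's lemma, $A(M')^{\rm new}=0$ implies $A(M)^{\rm new}=0$. Apply (3) to the maximal subextension of $F/K$ of degree prime to $p$, and ascend to $F$ in steps of degree $p$. This proves Theorem A. ∎

## 6. Proof of Theorem B

Now $p=3$, $\pi=\sqrt{-3}$, $K=\mathbb Q(\pi)$ and $F=\mathbb Q(\mu_9)$. Let $n$ be large, and put
$$d=\ell^{n+1},\qquad\delta=\ell^n-\ell^{n-1}.$$
The $\delta$ faithful characters of $\operatorname{Gal}(K_n/K)$ have conductor $d$. Note that $d\equiv1\pmod3$ for odd $n$, and $d\equiv-1\pmod 3$ for even $n$.

### 6.1. Two local functionals

Only $\pi$ ramifies in $F/K$, and it splits completely in $K_\infty$ by Step 1 of §4. Fix $\overline{\mathbb Q}\subset\overline{\mathbb Q}_3$, so that $K_n\subset\mathbb Q_3(\pi)$. On the units of $\mathbb Q_3(\pi)$ define homomorphisms to $\mathbb F_3$ by
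$$a(y)=\frac{y^2-1}{\pi}\bmod\pi,\qquad b(y)=\frac{N_{\mathbb Q_3(\pi)/\mathbb Q_3}(y)-1}{3}\bmod3 .$$

By norm functoriality of local reciprocity, $y$ is a norm from $\mathbb Q_3(\mu_9)$ exactly when $b(y)=0$.

If $a(y)=0$, then $\pm y=1+3z$ with $z$ integral, and $b(y)=2z\bmod\pi$. So $a(y)=b(y)=0$ forces $\pm y\equiv1\pmod{\pi^3}$. In that case $y^{1/3}$ generates an unramified extension of $\mathbb Q_3(\pi)$.

Put $V=(\mathcal O_{K_n}^\times/3)^{\rm new}$. By (3) for the base field $K$, and by (4), the group $(A(FK_n)^{\rm new})_J$ is the cokernel of
$$\beta:V\to\mathbb F_3[\operatorname{Gal}(K_n/K)]^{\rm new},\qquad y\mapsto\sum_\sigma b(\sigma y)\sigma^{-1}.\tag5$$
Both spaces have dimension $\delta$.

**Proposition 7.** *For large odd $n$, $a$ vanishes on $V$. For large even $n$, $b$ vanishes on $V$.*

*Deduction of Theorem B.* Let $n$ be odd and $y\in\ker\beta$. Both $a$ and $b$ vanish on all conjugates of $y$, so $K_n(y^{1/3})/K_n$ is everywhere unramified. By Kummer theory, $y$ defines an element of $\operatorname{Hom}(A(K_n),\mu_3)^{\rm new}$, which is zero by (3). So $\beta$ is injective, hence bijective. Nakayama's lemma gives $A(FK_n)^{\rm new}=0$.

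Let $n$ be even. Then $\beta=0$, so $e_n-e_{n-1}\ge\delta$. The new characters of $\operatorname{Gal}(FK_n/K)$ form $\delta$ triples $\chi,\psi\chi,\psi^2\chi$. By Theorem 4, Proposition 5, (2) and Lemma 6,
$$e_n-e_{n-1}\le\delta\,(0+\tfrac12+\tfrac12)=\delta .\qquad∎$$

It remains to prove Proposition 7.

### 6.2. Explicit representatives

Consider the curve
$$E:\ Y^2=X^3-\pi X^2-X .$$
With $x=1+\pi X$ it becomes $\pi^3Y^2=x^3-1$, so $E(\mathbb C)\cong\mathbb C/\mathcal O_K$. It has good reduction $Y^2=X^3-X$ at $\pi$, with trace of Frobenius $0$. Thus $E[d]$ is unramified at $\pi$, and Frobenius acts on it as $[\pm\pi]$.

For a cyclic subgroup $C\subset E$ of $\ell$-power order, let $C^+=(C\setminus0)/\pm1$ and
$$w_C=\prod_{P\in C^+}x(P),\qquad s_C=\sum_{P\in C^+}g(P,\mathcal O_K)\in\mathcal U .$$
Let $\mathbb Q_9$ be the unramified quadratic extension of $\mathbb Q_3$, with ring of integers $\mathbb Z_9$. The square of Frobenius preserves $C$. So $w_C$ is a $3$-adic unit in $L=K^{ab}\cap\mathbb Q_9(\pi)$.

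Let $\mathcal W\subset L^\times$ be generated by the quotients $w_C/w_{C'}$, with $C,C'$ cyclic of order $d$. This group is $G$-stable.

**Lemma 8.** *Every class in $V$ is represented by a unit lying in $\mathcal W\cdot L^{\times3}$.*

*Proof.* For the lattice $\mathcal O_K$, the function $\mathfrak k(\pi z)/\mathfrak k(z)^3$ is a constant multiple of $\wp(z)$, and hence of $x$. So $s_{\pi C}-s_{\pi C'}$ equals $w_C/w_{C'}$ in $\mathcal U/3$. Multiplication by $\pi$ permutes the cyclic subgroups of order $d$. Therefore all differences $s_C-s_{C'}$ lie in the image of $\mathcal W$ in $\mathcal U/3$.

We have $\operatorname{Gal}(K(d)/K)=(\mathcal O_K/d)^\times/\mu_6$. For a faithful character $\chi$ of $\operatorname{Gal}(K_n/K)$, (S3) gives
$$\varepsilon_\chi=\sum_\alpha\chi(\alpha)(s_{C_\alpha}-s_{\ell C_\alpha}),\qquad C_\alpha=\langle\alpha^{-1}/d\rangle,$$
where $\alpha$ runs over $(\mathcal O_K/d)^\times/\mu_6(\mathbb Z/d)^\times$. The terms $s_{\ell C_\alpha}$ cancel, since they depend only on $\alpha$ mod $d/\ell$ and $\chi$ has conductor $d$. Also $\sum\chi(\alpha)=0$. So $\varepsilon_\chi$ is an $R$-linear combination of differences $s_C-s_{C'}$.

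By (3), the image of $V$ in $\mathcal U/3$ therefore lies in the image of $\mathcal W$. So if $y$ represents a class in $V$, there is $w\in\mathcal W$ such that $y/w$ is a cube in $K^{ab}$. Let $\rho\in G$ restrict to a generator of $T_n$. Lemma 1 gives $\rho y/y\in\mathcal W\cdot L^{\times3}$. Finally, $\rho-1$ is bijective on $V$. ∎

Let $a',b'$ be the composites of $a,b$ with the norm from $\mathbb Q_9(\pi)$ to $\mathbb Q_3(\pi)$. They restrict to $2a,2b$ on the units of $\mathbb Q_3(\pi)$. By Lemma 8, Proposition 7 follows from the next lemma.

**Lemma 9.** *Let $C\subset E$ be cyclic of order $d$.*

1. *If $d\equiv1\pmod3$, then $a'(w_C)=0$.*
2. *If $d\equiv-1\pmod3$, then $b'(w_C)$ is independent of $C$.*

### 6.3. Proof of Lemma 9

Let $S_j\in\mathbb F_9$ be the reduction of $\sum_{P\in C^+}X(P)^j$, and let $\operatorname{Tr}$ be the trace from $\mathbb F_9$ to $\mathbb F_3$. We first show that
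$$a'(w_C)=2\operatorname{Tr}S_1,\qquad b'(w_C)=\operatorname{Tr}(S_4-S_2).\tag6$$
The first formula follows from $w_C=\prod(1+\pi X(P))$.

For the second, fix $P\in C^+$ and let primes denote Frobenius conjugates. The formula for $[\pi]$ gives $x'=(4-x^3)/(3x^2)$, that is,
$$(1+\pi X)^2(1+\pi X')=1+\pi(X^3-\pi X^2-X).$$
Expanding gives $X'\equiv X^3+\pi(X^2+X^4)\pmod3$.

Write $X=\xi+\pi\eta$, with $\xi,\eta$ integers of $\mathbb Q_3^{\rm ur}$. Modulo $3$ we have $X'\equiv\xi^3+\pi\eta^3$ and $X^3\equiv\xi^3$. Hence $\eta^3\equiv\xi^2+\xi^4\pmod 3$. Summing over $C^+$ shows that the reduction of $\sum\eta$ lies in $\mathbb F_9$ and has trace $\operatorname{Tr}(S_2+S_4)$.

The norm of $x$ to $\mathbb Q_3^{\rm ur}$ is
$$(1-3\eta)^2+3\xi^2\equiv1+3(\eta+\xi^2)\pmod9 .$$
So $b'(w_C)=\operatorname{Tr}(S_4+2S_2)$, which proves (6).

Now lift the reduction of $C$ to a subgroup $C_0$ of the curve $E_0:Y^2=X^3-X$ over $\mathbb Z_9$. Put $h=(d-1)/2$ and $t_j=\sum_{P\in C_0^+}X(P)^j\in\mathbb Z_9$. Then $t_j$ reduces to $S_j$. By Vélu's formulas [Ve], the normalised model of $E_0/C_0$ is $Y^2=X^3+AX+B$, where
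$$A=10h-1-30t_2,\qquad B=42t_1-70t_3 .$$

*Case 1: $d\equiv1\pmod 3$.* Here $h\equiv0\pmod 3$, so the cubic reduces to $X^3-X-S_1^3$. The image of $(0,0)$ is a $\mathbb Q_9$-rational point of order $2$. Hence $S_1^3=r^3-r$ for some $r\in\mathbb F_9$. This gives $\operatorname{Tr}S_1=0$, which proves part 1.

*Case 2: $d\equiv-1\pmod 3$.* Let $\psi_3$ denote the third division polynomial. For any elliptic curve $\mathcal E$ in characteristic zero and any cyclic subgroup $\mathcal C$ of order $d$, the normalised quotient satisfies
$$\Delta(\mathcal E/\mathcal C)\prod_{P\in\mathcal C^+}\psi_3(P)^3=\pm\Delta(\mathcal E)^d,\tag7$$
with a sign depending only on $d$.

To prove (7), work over $\mathbb C$, where $\psi_3(z)=\mathfrak k(3z)/\mathfrak k(z)^9$. Multiplication by $3$ permutes $\mathcal C^+$, so (S2) gives
$$\prod_{\mathcal C^+}|\psi_3(P)|^3=|\Delta(\mathcal E)|^{2h}\prod_{\mathcal C^+}|g(P)|^{-24}=\frac{|\Delta(\mathcal E)|^{d}}{|\Delta(\mathcal E/\mathcal C)|}.$$
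The ratio of the two sides of (7) is thus a holomorphic function of absolute value $1$ on $Y_0(d)$, defined over $\mathbb Q$. It is therefore the constant $\pm1$.

Apply (7) to $(E_0,C_0)$. We have
$$\Delta(E_0/C_0)=-16(4A^3+27B^2)\equiv-64A^3\pmod{27}.$$
So the unit $\big(A\prod\psi_3(P)\big)^3$ is independent of $C$ modulo $27$. Units of $\mathbb Z_9$ whose cubes agree mod $27$ agree mod $9$. Hence $A\prod\psi_3(P)$ is independent of $C$ modulo $9$.

On $E_0$ we have $\psi_3=3X^4-6X^2-1$. Also $h\equiv-1\pmod 3$, so $10h-1\equiv1\pmod3$. Modulo $9$,
$$A\equiv(10h-1)(1-3t_2),\qquad\prod_{C_0^+}\psi_3(P)\equiv(-1)^h(1-3t_4+6t_2).$$
Their product is $(-1)^h(10h-1)\big(1-3(t_4-t_2)\big)$. So $S_4-S_2$ is independent of $C$, and (6) proves part 2. ∎

This completes the proofs of Proposition 7 and Theorem B.
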